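\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{out}{Outline}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\lk}{lk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}
\title{The diagonal problem for Poincar\'e spaces}
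\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the question of whether the diagonal of a finite Poincar\'e duality space always admits a Poincar\'e embedding. It does in every even dimension $\ge 4$, and there are counterexamples in every odd dimension $\ge 3$. For finite fundamental groups we compute the obstruction, which turns out to be an equivariant semicharacteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The diagonal of a closed manifold has a tubular neighborhood. Its boundary is the tangent sphere bundle, and its complement is the configuration space of two points. The \emph{diagonal problem} asks whether every finite Poincar\'e duality space carries the homotopy-theoretic counterpart of this decomposition (see \cite{Klein_survey}, \cite{Klein_diag}, \cite{Klein-Naef}).

Earlier work gave affirmative answers in special cases. Klein treated $2$-connected spaces in \cite{Klein_haef}. In \cite{Klein_diag} he defined an obstruction $\mu_M$, complete in dimensions $\ge4$, in a group generated by the non-trivial conjugacy classes of $\pi_1(M)$. This disposed of the simply connected case. Klein and Naef \cite{Klein-Naef} related $\mu_M$ to the Reidemeister trace of the identity, and deduced that it vanishes under conditions on the fundamental group. For a finite Poincar\'e space, their relation says that $\mu_M$ has order at most two. As far as we know, no space with $\mu_M\neq0$ has been exhibited. The subject of this paper is the remaining $2$-torsion.

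\subsection{Embedding the diagonal}
Let $M$ be a connected, homotopy finite Poincar\'e duality space of dimension $d\ge3$, not necessarily orientable, and set $\pi=\pi_1(M)$. The diagonal of $M$ \emph{Poincar\'e embeds} if there is a homotopy pushout of homotopy finite spaces
\begin{equation}\label{eqn:embedding}
\xymatrix{
E \ar[r]\ar[d] & C\ar[d]\\
M\ar[r]_-{\Delta} & M\times M
}
\end{equation}
in which $E\to M$ is a $(d-1)$-spherical fibration and $[M\times M]$ makes the mapping cylinder pairs $(M,E)$ and $(C,E)$ into Poincar\'e pairs.

\begin{bigthm}[Counterexamples]\label{bigthm:counter}
For every odd $d\ge3$ there is a finite Poincar\'e duality space of dimension $d$ whose diagonal does not Poincar\'e embed. If $d\equiv3 \bmod 4$, it can be chosen orientable, with fundamental group the symmetric group $\Sigma_3$.
\end{bigthm}

An element of a group is \emph{real} if it is conjugate to its inverse.

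\begin{bigthm}[Existence]\label{bigthm:exist}
Assume $d\ge4$. The diagonal of $M$ Poincar\'e embeds in each of the following cases:
\begin{enumerate}[(i).]
\item $d$ is even;
\item no real element $g\ne1$ of $\pi$ is conjugate to $g^{2^k}$ for some $k\ge1$.
\end{enumerate}
\end{bigthm}

\begin{rem}
When the obstruction group is torsion free, for instance when $M$ is orientable and $d$ is even, Theorem \ref{bigthm:exist} already follows from \cite{Klein_diag} and \cite{Klein-Naef}. Our contribution is the case in which it has torsion. An element conjugate to its $2^k$-th power either has odd order or lies in a subgroup isomorphic to $\Z[1/2]$. Thus (ii) holds for abelian groups, for finite $2$-groups, and for torsion free subgroups of $GL_n(\Z)$.
\end{rem}

\subsection{Finite fundamental groups}
Suppose that $d$ is odd and $\pi$ is finite. Let $g\neq1$ be a real element of odd order, and let $P$ be a Sylow $2$-subgroup of its centralizer. Then $g$ acts on the quotient $\tilde M/P$ of the universal cover. With $\F$ the field of two elements, set
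\[
\kappa_M(g)=\sum_{i<d/2}\trace\bigl(g^*\mid H^i(\tilde M/P;\F)\bigr)\in\F .
\]

\begin{bigthm}[Semicharacteristic Criterion]\label{bigthm:finite}
Assume that $\pi$ is finite and $d\ge5$ is odd. The diagonal of $M$ Poincar\'e embeds if and only if $\kappa_M(g)=0$ for every real element $g\ne1$ of odd order. The condition is also necessary when $d=3$.
\end{bigthm}

The congruence in Theorem \ref{bigthm:counter} is explained by the next result. Recall that a group is \emph{conjugacy separable} if any two non-conjugate elements remain so in some finite quotient.

\begin{bigthm}[Dimensions $4k+1$]\label{bigthm:4k+1}
Assume that $M$ is orientable of dimension $4k+1\ge5$, and that $\pi$ is finite or, more generally, conjugacy separable. Then the diagonal of $M$ Poincar\'e embeds.
\end{bigthm}

\begin{rem}
We do not know whether Theorem \ref{bigthm:4k+1} holds for all groups, nor whether the condition of Theorem \ref{bigthm:finite} is sufficient when $d=3$.
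\end{rem}

\subsection{Space forms}
For an odd prime $p$ and $n\ge4$, let $Q(2^n,p,1)$ be the semidirect product of $\Z/p$ with the generalized quaternion group of order $2^n$, where the kernel of the action is a quaternion subgroup of index two.

\begin{bigthm}[Space Forms]\label{bigthm:space-forms}
Assume $\tilde M\simeq S^d$, with $d\ge5$ odd. The diagonal of $M$ fails to Poincar\'e embed if and only if, for some odd prime $p$,
\begin{enumerate}[(i).]
\item $\pi$ contains a dihedral group of order $2p$, or
\item $d\equiv3\bmod8$ and $\pi$ contains a group $Q(2^n,p,1)$ with $n\ge4$.
\end{enumerate}
Either condition also rules out an embedding when $d=3$.
\end{bigthm}

\begin{rem}
Conditions (i) and (ii) are the obstructions to free actions on spheres found by Milnor \cite{Milnor} and Lee \cite{Lee}. They showed that such an $M$ is not homotopy equivalent to a manifold. Theorem \ref{bigthm:space-forms} says that it lacks even a Poincar\'e embedded diagonal, and that nothing else obstructs one.
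\end{rem}

\subsection{Remarks on the approach}
We start from the idea which drives Klein's non-simply connected Poincar\'e surgery \cite[\S8]{Klein_surgery}, and which is already present in \cite{Klein_compression} and \cite{Klein_diag}: in the middle dimension, the double points of a Poincar\'e immersion are counted by the equivariant stable Hopf invariant of its collapse map. In the universal cover of $M\times M$, the diagonal has one sheet for each element of $\pi$. We show that the part of the Hopf invariant which involves two different sheets is, mod $2$, a primary cohomology operation applied to the dual class of the diagonal.

Two computations then become possible. The first shows that the obstruction is fixed by the squaring map $g\mapsto g^2$. This is an analogue of the Frobenius invariance of Hattori--Stallings ranks \cite{Bass}, and it is proved by localizing at the fixed points of the flip on $M\times M$. The second expresses the coefficients that survive as Evens norms \cite{Evens}. For a dihedral group acting on a homotopy sphere, it is a cohomological form of Milnor's argument \cite{Milnor}. The quadratic function that appears there was used by Hambleton and Milgram \cite{HM} for Poincar\'e transversality, and the numbers $\kappa_M(g)$ are character values of Lee's semicharacteristic \cite{Lee}, \cite{Davis}.

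\begin{out}
Section \ref{sec:prelim} fixes notation. In Section \ref{sec:operation} we define the operation and the invariant $\bar\mu_M$, and in Section \ref{sec:Hopf} we compare $\bar\mu_M$ with the Hopf invariant. The squaring relation and Theorem \ref{bigthm:exist} are proved in Section \ref{sec:squaring}. Section \ref{sec:trace} establishes the trace formula and Theorems \ref{bigthm:counter} and \ref{bigthm:finite}. The last two sections prove Theorems \ref{bigthm:4k+1} and \ref{bigthm:space-forms}. The non-embedding statements do not depend on Section \ref{sec:Hopf}.
\end{out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Since $d\ge3$, we may take $M$ to be a finite complex of dimension $d$ \cite{Wall_PD}. Its orientation character is $w\colon\pi\to\{\pm1\}$. We put
\[
X=M\times M,\qquad \Gamma=\pi\times\pi .
\]
Homology and cohomology have coefficients in $\F$ unless others are shown. The generator of $H^1(B\Z_2)$ is $e$, and $Y_{hG}$ is the Borel construction of a $G$-space $Y$.

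For a group $G$, let $\cC(G)$ be the set of non-identity elements modulo conjugation and inversion. Write $\cl g\in\F[\cC(G)]$ for the class of $g$, with $\cl1=0$. The \emph{squaring map}
\[
\Phi\colon\F[\cC(G)]\to\F[\cC(G)],\qquad \Phi\cl g=\cl{g^2},
\]
is natural for group homomorphisms.

\subsection{Coverings as coefficients}
A covering space $S\to B$, with any number of sheets, determines a local system $\F[S]$ whose stalks have the fibers of $S$ as bases. We abbreviate $H^*(B,A;\F[S])$ to $H^*(B,A;S)$, and use the same letter for a covering and its pullbacks. Products of coverings over the same base are taken fiberwise. The covering formed by the two-element subsets of the fibers is $S^{(2)}$.

A \emph{partial map} $f\colon S\to S'$ is a map of coverings defined on a subcovering of $S$. Extended by zero, it gives a map of local systems. It also induces a partial map $f^{(2)}\colon S^{(2)}\to S'^{(2)}$, defined on the pairs whose members have two distinct images.

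If $\Z_2$ acts on $S$ over $B$, we may regard $S$ as a covering of $B\times B\Z_2$. When the action is free, there is an isomorphism
\begin{equation}\label{eqn:sigma}
\sigma\colon H^*(B,A;S/\Z_2)\xrightarrow{\ \cong\ }H^*((B,A)\times B\Z_2;S),
\end{equation}
given by pulling back and replacing each orbit by the sum of its two points. Indeed, the stalks of $\F[S]$ are free $\F[\Z_2]$-modules, so the spectral sequence of the projection to $B$ has a single row.

\subsection{The diagonal class}
Let $\Pi\to X$ be the covering whose fiber $\Pi(x,y)$ is the set of homotopy classes of paths from $y$ to $x$. It corresponds to the set $\pi$ with the $\Gamma$-action $(a,b)s=asb^{-1}$. The constant paths form a section $1$ of $\Pi$ over the diagonal, so $\Delta$ defines a class $\Delta_*[M]\in H_d(X;\Pi)$. The \emph{diagonal class} is its Poincar\'e dual:
\[
U\in H^d(X;\Pi),\qquad U\cap[X]=\Delta_*[M].
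\]
We label pairs of sheets by
\[
\ell\colon\Pi^{(2)}\to\cC(\pi),\qquad \ell\{s,t\}=\cl{st^{-1}} .
\]
This map identifies $\cC(\pi)$ with the set of $\Gamma$-orbits in $\pi^{(2)}$.

\subsection{Squares and norms}
For $u\in H^n(B;S)$, Steenrod's external square is a class
\[
\cP(u)\in H^{2n}((B\times B)_{h\Z_2};p_1^*S\times p_2^*S).
\]
It is represented by $\varepsilon\otimes u\otimes u$, where $\varepsilon$ is the augmentation of the chains on $E\Z_2$. It is natural in $B$ and in the local system, it restricts to $u\times u$ on $B\times B$, and it has an evident version for pairs. For constant coefficients and a finite complex $B$, we need the following facts \cite[ch.~VII, VIII]{Steenrod}.
\begin{enumerate}
\item[(P1)] $\cP$ is additive modulo transfers. The transfers and the classes $e^j\cP(u)$ span $H^*((B\times B)_{h\Z_2})$.
\item[(P2)] On the diagonal $B\times B\Z_2$, transfers restrict to zero and $\cP(u)$ restricts to $\sum_j\Sq^ju\times e^{n-j}$.
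\end{enumerate}

Let $\hat B\to B$ be a double cover with deck transformation $\theta$. The \emph{norm} $N(u)\in H^{2n}(B)$ of $u\in H^n(\hat B)$ is the pullback of $\cP(u)$ along the equivariant map $x\mapsto(x,\theta x)$. It is natural for maps of double covers, and
\begin{equation}\label{eqn:norm}
N(uv)=N(u)N(v),\qquad N(u+v)=N(u)+N(v)+\tr(u\cup\theta^*v)
\end{equation}
(cf.~\cite{Evens}). When $n$ is even, we also have
\begin{equation}\label{eqn:Sq1}
\Sq^1N(u)=\tr(u\cup\theta^*\Sq^1u).
\end{equation}
To see this, lift $u$ to an integral cochain with $\delta u=2v$. The coboundary of the equivariant integral cochain $\varepsilon\otimes u\otimes u$ is then $2\varepsilon\otimes(u\otimes v+v\otimes u)$.

\begin{lem}\label{lem:localize}
Suppose that $z\in H^{2d}((M\times M)_{h\Z_2})$ restricts on $M\times B\Z_2$ to $y\times e^d$, where $y\in H^d(M)$. Then
\[
\langle z|_X,[X]\rangle=\langle y,[M]\rangle .
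\]
\end{lem}

\begin{proof}
By (P1), $z=\sum_{i=0}^de^{2d-2i}\cP(y_i)+\tr(v)$ with $y_i\in H^i(M)$. If $y_j=0$ for $j<i$, then by (P2) the component of $\Delta^*z$ in $H^i(M)\times e^{2d-i}$ is $y_i\times e^{2d-i}$. Inductively, $y_i=0$ for $i<d$, and $y_d=y$. Hence $z|_X$ is the sum of $y\times y$, of $v$, and of the flip of $v$. The last two terms have the same value on $[X]$.
\end{proof}

\section{The double point operation}\label{sec:operation}

The covering $S\times S$ is the disjoint union of its diagonal and of the ordered pairs of distinct points. The flip acts freely on the second part, with quotient $S^{(2)}$. By \eqref{eqn:sigma}, the following definition makes sense.

\begin{defn}
For $u\in H^n(B,A;S)$, let $\gamma(u)\in H^{2n}(B,A;S^{(2)})$ be the class such that
\begin{equation}\label{eqn:gamma}
\Delta^*\cP(u)=D(u)+\sigma\gamma(u)\ \in H^{2n}((B,A)\times B\Z_2;S\times S),
\end{equation}
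where $D(u)$ has coefficients in the diagonal of $S\times S$.
\end{defn}

\begin{lem}\label{lem:gamma}
The operation $\gamma$ is natural in $(B,A)$ and has the following properties.
\begin{enumerate}[(i).]
\item $\gamma(f_*u)=f^{(2)}_*\gamma(u)$ for every partial map $f$.
\item If $u$ is the image of a class in $H^n(B,A)$ under a section of $S$, then $\gamma(u)=0$.
\item If $S$ is trivial, then the $\{s,t\}$-component of $\gamma(u)$ is $u_s\cup u_t$.
\item If $S=\hat B$ has two sheets, then $\gamma=N$ under $H^n(B;S)\cong H^n(\hat B)$, and likewise for pairs.
\end{enumerate}
\end{lem}

\begin{proof}
The map $f\otimes f$ preserves the diagonal summands, and it carries the orbit sum $(s,t)+(t,s)$ to the orbit sum of $f^{(2)}\{s,t\}$. This gives (i). Part (ii) follows, since a one-point set has no two-element subsets. For (iii), restrict \eqref{eqn:gamma} to a point of $B\Z_2$.

In (iv), the coefficients of $\cP(u)$ are given by the four-sheeted covering $(\hat B\times\hat B)_{h\Z_2}$, and by naturality $\cP(u)$ corresponds to the external square formed on $\hat B$. Over $B\times B\Z_2$, the off-diagonal part of this covering is $\{(x,\theta x)\}_{h\Z_2}\simeq B$. The restriction of the external square to it is the norm.
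\end{proof}

\begin{lem}\label{lem:top}
Let $\Z_2$ act freely on a covering $S$ of $M$, and let $S_+$ be obtained by adding one fixed sheet. Suppose that $u\in H^d(M\times B\Z_2;S_+)$ has $S$-component $\sigma(y)$, with $y\in H^d(M;S/\Z_2)$. Then $\gamma(u)$ is the image of $y\times e^d$ under the inclusion $S/\Z_2\subset S_+^{(2)}$.
\end{lem}

\begin{proof}
The action of $\Z_2$ on the complement of $S/\Z_2$ in $S_+^{(2)}$ is free. By \eqref{eqn:sigma}, the corresponding component of $\gamma(u)$ lies in a cohomology group of $M$ in degree $2d$, so it is zero.

To find the other component, we may discard the fixed sheet, by Lemma \ref{lem:gamma}(i). The class $y$ lifts to the cohomology of $M$ relative to its $(d-1)$-skeleton. By naturality and excision, it suffices to prove the formula with $(D^d,S^{d-1})$ in place of $M$. There $S$ is a union of free orbits, and by Lemma \ref{lem:gamma}(i) we may treat one orbit at a time. For one orbit, Lemma \ref{lem:gamma}(iv) identifies $\gamma(\sigma y)$ with the norm of $y$ for the double cover $(D^d,S^{d-1})\times E\Z_2$. This norm is $\Delta^*\cP(y)=y\times e^d$.
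\end{proof}

\begin{defn}
The \emph{mod $2$ diagonal invariant} of $M$ is
\[
\bar\mu_M=\langle\ell_*\gamma(U),[X]\rangle\in\F[\cC(\pi)].
\]
The coefficient of $\cl g$ in it is denoted by $\bar\mu_M(g)$.
\end{defn}

\begin{prop}\label{prop:necessary}
If the diagonal of $M$ Poincar\'e embeds, then $\bar\mu_M=0$.
\end{prop}

\begin{proof}
Given \eqref{eqn:embedding}, let $U_0\in H^d(X,C;\Pi)\cong H^d(M,E;\Pi)$ be the image of the Thom class under the section $1$. The cap product of the Thom class with the fundamental class of $(M,E)$ is $[M]$. Hence $U_0$ restricts to $U$ on $X$. By Lemma \ref{lem:gamma}(ii) and excision, $\gamma(U_0)=0$. Therefore $\gamma(U)=0$.
\end{proof}

\section{The Hopf invariant of the diagonal}\label{sec:Hopf}

The goal of this section is the following form of the obstruction theory of \cite{Klein_diag} and \cite{Klein-Naef}. The new ingredient is Lemma \ref{lem:compare}. We go through the other steps as well, in order to keep track of the orientation character.

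\begin{thm}\label{thm:complete}
Assume $d\ge4$.
\begin{enumerate}[(i).]
\item If $\bar\mu_M(g)\ne0$, then $g$ is real and $(-1)^dw(g)=-1$.
\item If $\bar\mu_M=0$, then the diagonal of $M$ Poincar\'e embeds.
\end{enumerate}
\end{thm}

\subsection{Immersions and Hopf invariants}
For based free $\Gamma$-complexes $A$ and $T$, let $\{A,T\}_\Gamma$ be the group of equivariant stable homotopy classes, and let $D_2T=(T\wedge T)\wedge_{\Z_2}(E\Z_2)_+$. The stable Hopf invariant
\[
H\colon\{A,T\}_\Gamma\to\{A,D_2T\}_\Gamma
\]
is induced by a natural map $QT\to QD_2T$, where $Q=\Omega^\infty\Sigma^\infty$. It vanishes on unstable maps and satisfies
\begin{align}
\tr H(f)&=f\cup f-\Delta_T\circ f, \label{eqn:transfer}\\
H(f'\circ f)&=H(f')\circ f+D_2(f')\circ H(f) \label{eqn:composition}
\end{align}
(see \cite{Klein_Hopf} and \cite[thm.~6.2]{Klein_surgery}).

Let $(V,\partial V)$ be a Poincar\'e pair of dimension $2d$. A \emph{Poincar\'e immersion} $\varphi$ of $V$ in $X$ is a codimension zero Poincar\'e embedding of $V\times D^j$ in $X\times D^j$ for some $j$. A map $V\to X$ underlies an immersion if and only if it pulls the Spivak fibration of $X$ back to that of $V$ (\cite{Klein_immersion}, \cite[thm.~3.6]{Klein_surgery}). An immersion has a stable collapse map
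\[
c\in\{\tilde X_+,T\}_\Gamma,\qquad T=\tilde V/\partial\tilde V,
\]
where tildes denote pullback to the universal cover of $X$. We quote the middle-dimensional case of Klein's compression theorem.

\begin{thm}[Klein \cite{Klein_compression}, \cite{Klein_diag}]\label{thm:compress}
Assume that $d\ge4$, that $V$ has the homotopy type of a finite complex of dimension $\le d$, and that $(V,\partial V)$ is $(d-1)$-connected. If $H(c)=0$, then the underlying map of $\varphi$ Poincar\'e embeds.
\end{thm}

For framed spheres this is \cite[thm.~8.2]{Klein_surgery}. One may equally use the Hopf invariant formed fiberwise over $X$. Since $X$ has dimension $2d$, both versions are the same class in $H^{2d}(X;H_{2d}(D_2T;\Z))$.

\subsection{Immersing the diagonal}
Since $\dim M=d$, there is a $(d-1)$-spherical fibration $\tau$ over $M$ which is stably inverse to the Spivak fibration $\nu$. Let $(V,\partial V)$ be its mapping cylinder pair. The Spivak fibration of $V$ is $2\nu$, so $\Delta$ underlies an immersion $\varphi$ of $V$ in $X$. We call any such $\varphi$ an \emph{immersion of the diagonal}.

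In this case $T=\bigvee_{s\in\pi}T_s$, where each $T_s$ is a copy of the Thom space of $\tau$ over $\tilde M$. Thus $T$ is $(d-1)$-connected, and $H_d(T;\Z)=\Z[\pi]$ with the action $(a,b)s=w(a)asb^{-1}$. The collapse has degree one. It therefore pulls the Thom class back to the integral Poincar\'e dual $U_\Z$ of the diagonal, whose mod $2$ reduction is $U$.

As in \cite[lem.~8.4]{Klein_surgery}, obstruction theory and duality give
\[
\{\tilde X_+,T\wedge T\}_\Gamma\cong\Z^{w\times w}\otimes_{\Z[\Gamma]}\Z[\pi\times\pi]\cong\Z[\bar\pi].
\]
Here $\bar\pi$ is the set of conjugacy classes, and the last map sends $1\otimes(s,t)$ to $w(t)[st^{-1}]$. The flip acts by $(s,t)\mapsto(-1)^d(t,s)$. In the same way, we obtain
\begin{equation}\label{eqn:Q}
\{\tilde X_+,D_2T\}_\Gamma\cong\Z[\bar\pi]\big/\bigl([g]-(-1)^dw(g)[g^{-1}]\bigr).
\end{equation}
This group has one cyclic summand generated by $[1]$, and one for each element of $\cC(\pi)$. The summand of $g$ has order two if $g$ is real and $(-1)^dw(g)=-1$. Otherwise it is infinite. Write
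\[
H(c)=n(\varphi)[1]+\mu(\varphi),
\]
with $\mu(\varphi)$ in the summands indexed by $\cC(\pi)$. The class $\mu(\varphi)$ is Klein's obstruction $\mu_M$.

\begin{lem}[{cf.~\cite{Klein-Naef}}]\label{lem:torsion}
The class $\mu(\varphi)$ is a torsion element.
\end{lem}

\begin{proof}
The transfer from \eqref{eqn:Q} to $\Z[\bar\pi]$ is $[g]\mapsto[g]+(-1)^dw(g)[g^{-1}]$, and its kernel is the torsion subgroup. So it suffices to show that $\tr H(c)$ is a multiple of $[1]$. In \eqref{eqn:transfer}, the term $\Delta_T\circ c$ is such a multiple, because $\Delta_T$ has image in $\bigvee_sT_s\wedge T_s$. The other term is
\[
\langle U_\Z\cup U_\Z,[X]\rangle=\pm\langle\Delta^*U_\Z,[M]\rangle\in\Z[\bar\pi].
\]
Let $C_*$ be the cellular chain complex of $\tilde M$. The cycle $\Delta_*[M]$ defines the duality equivalence $C^{d-*}\to C_*$, and a cocycle for $U_\Z$ defines a homotopy inverse. Up to sign, the value of this cocycle on that cycle is the alternating sum of the Hattori--Stallings traces of the composite. This sum is a chain homotopy invariant, and $C_*$ is finite and free. It therefore equals $\chi(M)[1]$.
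\end{proof}

\begin{lem}\label{lem:compare}
The mod $2$ reduction of $\mu(\varphi)$ is $\bar\mu_M$.
\end{lem}

\begin{proof}
We compare the two on the universal example. Write $c=\epsilon\circ\hat c$, where $\hat c\colon\tilde X_+\to QT$ is unstable and $\epsilon$ is the stable evaluation map from $QT$ to $T$. Here $QT$ is replaced by a free $\Gamma$-complex containing $T$. By \eqref{eqn:composition}, $H(c)=H(\epsilon)\circ\hat c$.

Let $\tilde H^*_\Gamma$ denote reduced Borel cohomology. Let $\iota\in\tilde H^d_\Gamma(QT;\F[\pi])$ be the pullback of the Thom class along $\epsilon$, so that $\hat c^*\iota=U$. The map $H(\epsilon)$ defines a cohomology class with coefficients in $H_{2d}(D_2T;\Z)$. Reducing it mod $2$ and discarding the summands $D_2T_s$ gives
\[
\eta\in\tilde H^{2d}_\Gamma(QT;\F[\pi^{(2)}]).
\]
The reduction of $\mu(\varphi)$ is $\langle\ell_*\hat c^*\eta,[X]\rangle$. It is thus enough to prove that $\eta=\gamma(\iota)$.

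Both classes vanish on $T$. For $\eta$, this is because $\epsilon|_T$ is the identity. For $\gamma(\iota)$, it follows from Lemma \ref{lem:gamma}(ii), since $\tilde H^*_\Gamma(T)=H^*(V,\partial V)$ and $\iota|_T$ comes from the section $1$. So both classes lift to the pair $(QT,T)$. This pair is $(2d-1)$-connected, and hence
\[
H^{2d}_\Gamma(QT,T;\F[\pi^{(2)}])=\hom_\Gamma\bigl(H_{2d}(QT,T),\F[\pi^{(2)}]\bigr).
\]
The inclusion $T\to QT$ is stably split, so $H_{2d}(QT)\to H_{2d}(QT,T)$ is onto. Consequently, $\eta=\gamma(\iota)$ as soon as the two agree non-equivariantly. Non-equivariantly, the $\{s,t\}$-component of each is $\iota_s\cup\iota_t$, by \eqref{eqn:transfer} and by Lemma \ref{lem:gamma}(iii) respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
By Lemma \ref{lem:torsion}, $\mu(\varphi)$ lies in the summands of order two. Together with Lemma \ref{lem:compare}, this proves (i). It also shows that if $\bar\mu_M=0$, then $H(c)=n(\varphi)[1]$ for every immersion $\varphi$ of the diagonal.

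The coefficient $n(\varphi)$ is removed by changing $\tau$ (compare \cite{Klein_diag}). Let $V_0$ be the normal disk bundle of a smooth immersion $S^d\to D^{2d}$ with one double point, and immerse $V_0$ in the top cell of $X$. The Hopf invariant of this immersion is $\pm[1]$, according to the sign of the double point \cite[\S5]{Ranicki}. Joining it to $\varphi$ by a $1$-handle gives an immersion of $V\natural V_0$. Its Hopf invariant has three components: the invariants of the two summands, and the cup product of their dual classes. The third is zero, because $V_0\to X$ is null-homotopic.

Over the top cell of $M$, the space $V$ is a smooth handle $D^d\times D^d$. The usual tubing construction therefore embeds in $V\natural V_0$ the mapping cylinder $V'$ of a spherical fibration over $M\sharp S^d=M$. We obtain an immersion $\varphi'$ of the diagonal. The collapse from $V\natural V_0$ to $V'$ is unstable, and it sends the bottom homology generators of both summands to that of $V'$. By \eqref{eqn:composition}, $n(\varphi')=n(\varphi)\pm1$, and either sign can be arranged.

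After finitely many such steps, $H(c)=0$. Theorem \ref{thm:compress} now provides the square \eqref{eqn:embedding}.
\end{proof}

\section{Squaring and the proof of Theorem \ref{bigthm:exist}}\label{sec:squaring}

\begin{thm}[Squaring Relation]\label{thm:squaring}
For every $M$ of dimension $d\ge3$, one has $\Phi(\bar\mu_M)=\bar\mu_M$.
\end{thm}

Let $\Z_2$ act on $X$ by the flip, and on $\Pi$ by reversing paths. Then $\Pi$ is a covering of $X_{h\Z_2}$. We begin by extending $U$ to an equivariant class. The map
\[
j\colon X\times M\to X\times X,\qquad j(x,x',y)=((x,y),(x',y))
\]
is equivariant, where $\Z_2$ acts trivially on $M$ and exchanges the two factors of the target. So is the composition of paths
\[
m\colon\Pi(x,y)\times\Pi(x',y)\to\Pi(x,x'),\qquad m(s,t)=st^{-1}.
\]
The class $m_*j^*\cP(U)$ on $X_{h\Z_2}\times M$ has coefficients pulled back from the first factor. We may therefore form the slant product
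\[
Y=m_*j^*\cP(U)\big/[M]\ \in H^d(X_{h\Z_2};\Pi).
\]

\begin{lem}\label{lem:Y-underlying}
The restriction of $Y$ to $X$ is $U$.
\end{lem}

\begin{proof}
Let $q\colon M^3\to X$ forget the last coordinate, and let $\delta(x,y)=(x,y,y)$. Let $U_{13}$ and $U_{23}$ be the pullbacks of $U$ along the indicated projections of $M^3$. Then $U_{23}\cap[M^3]=\delta_*[X]$, with the constant paths as coefficients. Since $q\delta$ is the identity and $\delta^*U_{13}=U$, we get
\begin{align*}
Y|_X\cap[X]&=q_*m_*\bigl((U_{13}\cup U_{23})\cap[M^3]\bigr)\\
&=q_*\delta_*\bigl(\delta^*U_{13}\cap[X]\bigr)=U\cap[X].\qedhere
\end{align*}
\end{proof}

Over the diagonal, the fibers of $\Pi$ are the groups $\pi_1(M,x)$, and $\Z_2$ acts by inversion. Let $S\to M$ be the subcovering of elements $h$ with $h^2\ne1$. The action on $S$ is free. We identify $S_+$ with the union of $S$ and the section $1$. Over $X$, there is a partial map
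\[
m'\colon\Pi^{(2)}\to p_1^*(S/\Z_2),\qquad m'\{s,t\}=\{st^{-1},ts^{-1}\},
\]
defined when $(st^{-1})^2\neq1$. Set
\[
v=m'_*\gamma(U)\big/[M]\ \in H^d(M;S/\Z_2).
\]

\begin{lem}\label{lem:Y-fixed}
The restriction of $Y$ to $M\times B\Z_2$ has coefficients in $S_+$, and its $S$-component is $\sigma(v)$.
\end{lem}

\begin{proof}
On the subspace $x=x'$, the map $j$ is the diagonal of $X$. By \eqref{eqn:gamma}, the restriction of $Y$ is
\[
m_*D(U)\big/[M]+m_*\sigma\gamma(U)\big/[M].
\]
The first term has coefficients in the section $1$. In the second, $m$ carries the orbit sum $(s,t)+(t,s)$ to $h+h^{-1}$, where $h=st^{-1}$. This is zero if $h^2=1$. Otherwise it is the orbit sum of $m'\{s,t\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squaring}]
The labelling $\ell$ is invariant under reversal of paths, so we have a class
\[
z=\ell_*\gamma(Y)\in H^{2d}(X_{h\Z_2};\F[\cC(\pi)])
\]
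with constant coefficients. By Lemma \ref{lem:Y-underlying}, $\langle z|_X,[X]\rangle=\bar\mu_M$. By Lemmas \ref{lem:Y-fixed} and \ref{lem:top}, $z$ restricts on the diagonal to $\ell_*v\times e^d$. Applying Lemma \ref{lem:localize} to each coordinate of $z$, we find
\[
\bar\mu_M=\langle\ell_*v,[M]\rangle=\langle\ell_*m'_*\gamma(U),[X]\rangle .
\]
Finally, $\ell\{h,h^{-1}\}=\cl{h^2}$, so $\ell_*m'_*=\Phi_*\ell_*$. The right side is therefore $\Phi(\bar\mu_M)$.
\end{proof}

\begin{cor}\label{cor:periodic}
If $\bar\mu_M(g)\neq0$, then $g$ is conjugate to $g^{2^k}$ for some $k\ge1$. In particular, $w(g)=1$, and the image of $g$ in any finite group has odd order.
\end{cor}

\begin{proof}
By Theorem \ref{thm:squaring}, every class in the support of $\bar\mu_M$ is the square of a class in the support. The support is finite, so $\Phi$ permutes it. Hence $g^{2^i}$ is conjugate to $g^{\pm1}$ for some $i\ge1$, and we may take $k=2i$.
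\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:exist}]
Suppose that $\bar\mu_M(g)\neq0$. By Theorem \ref{thm:complete}(i), $g$ is real and $(-1)^dw(g)=-1$. By Corollary \ref{cor:periodic}, $g$ is conjugate to some $g^{2^k}$ and $w(g)=1$, so $d$ is odd. Each of the two hypotheses therefore forces $\bar\mu_M=0$. Now apply Theorem \ref{thm:complete}(ii).
\end{proof}

\section{The trace formula and the proofs of Theorems \ref{bigthm:counter} and \ref{bigthm:finite}}\label{sec:trace}

In this section $d$ is odd.

\subsection{Two free involutions}
Let $L$ be a finite covering space of $M$, with diagonal class $U_L\in H^d(L\times L)$. Let $\alpha$ and $\beta$ be free involutions of $L$ over $M$. Put $\theta=\alpha\times\beta$ and $B=(L\times L)/\theta$.

\begin{lem}\label{lem:two-involutions}
For the norm of the double cover $L\times L\to B$, one has
\[
\langle N(U_L),[B]\rangle=\sum_{i<d/2}\trace\bigl((\alpha\beta)^*\mid H^i(L)\bigr).
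\]
\end{lem}

\begin{proof}
By \eqref{eqn:norm}, $q(u)=\langle N(u),[B]\rangle$ is a quadratic function on $H^d(L\times L)$. Its bilinear form is $\lambda(u,v)=\langle\theta^*u\cup v,[L\times L]\rangle$.

Let $a\in H^i(L)$ and $b\in H^{d-i}(L)$. Then $N(a\times b)=N(a\times1)N(1\times b)$. By naturality, the two factors are pulled back from $H^{2i}(L/\alpha)$ and $H^{2d-2i}(L/\beta)$. Since $d$ is odd, one of these degrees exceeds $d$. Hence $q(a\times b)=0$.

Write $H^d(L\times L)=H^-\oplus H^+$, where $H^-$ is the sum of the $H^i(L)\otimes H^{d-i}(L)$ with $i<d/2$, and $H^+$ is the sum of the others. For degree reasons, $\lambda$ vanishes on $H^-$ and on $H^+$. By the previous paragraph, so does $q$. Decomposing $U_L=U^-+U^+$, we obtain
\[
q(U_L)=\lambda(U^-,U^+)=\lambda(U^-,U_L)=\langle\Delta^*\theta^*U^-,[L]\rangle .
\]
Now $U^-=\sum_ja_j\times b_j$, where the $a_j$ form a homogeneous basis of $\bigoplus_{i<d/2}H^i(L)$ and the $b_j$ form the dual basis. Therefore
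\[
q(U_L)=\sum_j\langle\alpha^*a_j\cup\beta^*b_j,[L]\rangle=\sum_j\langle\beta^*\alpha^*a_j\cup b_j,[L]\rangle,
\]
which is the asserted trace.
\end{proof}

\subsection{The trace formula}
Let $\rho\colon\pi\to G$ be a surjection onto a finite group, and let $\hat M\to M$ be the associated regular cover. Let $g\ne1$ be a real element of $G$ of odd order. Let $Z$ be its centralizer and $P$ a Sylow $2$-subgroup of $Z$.

The elements which conjugate $g$ to $g^{\pm1}$ form a group containing $Z$ with index two. Enlarging $P$ to a Sylow $2$-subgroup of this group, we find $r\in G$ with
\[
rgr^{-1}=g^{-1},\qquad rPr^{-1}=P,\qquad r^2\in P .
\]
Since $(gr)^2=r^2$, the elements $gr$ and $r$ induce free involutions $\alpha$ and $\beta$ of
\[
L=\hat M/P,
\]
and $\alpha\beta=g$ on $L$.

\begin{prop}\label{prop:trace}
The coefficient of $\cl g$ in $\rho_*\bar\mu_M\in\F[\cC(G)]$ is
\[
\sum_{i<d/2}\trace\bigl(g^*\mid H^i(L)\bigr).
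\]
\end{prop}

\begin{proof}
Regard $G$ as a covering of $X$, by means of the two-sided action of $G\times G$. Let $U_G\in H^d(X;G)$ be the image of $U$. By Lemma \ref{lem:gamma}(i),
\[
\rho_*\bar\mu_M=\langle\ell_*\gamma(U_G),[X]\rangle .
\]

Let $\Theta\subset G\times G$ be generated by $P\times P$ and $(gr,r)$. It has order $2|P|^2$, and $(\hat M\times\hat M)/\Theta$ is the space $B$ of Lemma \ref{lem:two-involutions}. The subset $P\amalg gP$ of $G$ is $\Theta$-invariant, and $(gr,r)$ exchanges its two parts. Collapsing each part to a point defines a partial map $f$, over $B$, from $G$ to the double cover $L\times L$. The orbit $P$ of $P\times P$ corresponds to the diagonal of $L$, one of the components of the preimage of the diagonal of $M$. Hence $f_*(U_G|_B)=U_L$.

Let $\cT\subset G^{(2)}$ be the set of pairs $\{gp',p\}$ with $p,p'\in P$, and let $\psi\colon\F[G^{(2)}]\to\F$ be its characteristic function. Parts (i) and (iv) of Lemma \ref{lem:gamma} give
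\[
N(U_L)=\psi_*\bigl(\gamma(U_G)|_B\bigr).
\]
Applying the transfer of $B\to X$, we get
\[
\langle N(U_L),[B]\rangle=\langle\psi'_*\gamma(U_G),[X]\rangle,
\]
where $\psi'=\sum_{\Theta a}\psi\circ a$ is the sum over the cosets of $\Theta$ in $G\times G$. The function $\psi'$ is constant on the orbit $O_c\subset G^{(2)}$ with label $c\in\cC(G)$. If the stabilizers of this orbit have order $s_c$, its value there is the reduction of the integer
\[
n_c=|O_c\cap\cT|\,s_c/|\Theta| .
\]
Thus $\langle N(U_L),[B]\rangle$ is the sum of the coefficients of $\rho_*\bar\mu_M$, weighted by the $n_c$.

By Corollary \ref{cor:periodic}, only classes of odd order occur in $\rho_*\bar\mu_M$. The label of $\{gp',p\}$ is $\cl{gp'p^{-1}}$. As $g$ commutes with the $2$-group $P$, this has odd order only if $p=p'$. So the only class that contributes is $c=\cl g$, and for it $|O_c\cap\cT|=|P|$. The stabilizer of $\{g,1\}$ contains the diagonal copy of $Z$ with index two, so $s_c=2|Z|$. Hence $n_c=|Z|/|P|$, which is odd. Lemma \ref{lem:two-involutions} completes the proof.
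\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:finite}]
Proposition \ref{prop:trace}, with $G=\pi$, shows that $\bar\mu_M(g)=\kappa_M(g)$ for real $g\ne1$ of odd order. Necessity follows from Proposition \ref{prop:necessary}. If $d\ge5$, then all other coefficients of $\bar\mu_M$ vanish, by Theorem \ref{thm:complete}(i) and Corollary \ref{cor:periodic}. Sufficiency then follows from Theorem \ref{thm:complete}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:counter}]
Swan \cite{Swan} constructed a finite $3$-dimensional complex $K$ with fundamental group $\Sigma_3$ and $\tilde K\simeq S^3$. It is an orientable Poincar\'e duality space \cite[\S4]{Wall_PD}. Set $M=K\times W$, where
\[
W=\begin{cases}
\mathbb{CP}^{(d-3)/2}, & d\equiv3\bmod4,\\
\mathbb{RP}^{d-3}, & d\equiv1\bmod4.
\end{cases}
\]
A $3$-cycle $g\in\Sigma_3$ is real. In both cases $\tilde M/P=\tilde K\times W$, and $g$ acts trivially on the mod $2$ cohomology of this space. By duality, $\kappa_M(g)$ is half the total Betti number of $S^3\times W$, reduced mod $2$. That half is the total Betti number of $W$, which is odd. By Theorem \ref{bigthm:finite}, the diagonal of $M$ does not Poincar\'e embed.
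\end{proof}

\section{Proof of Theorem \ref{bigthm:4k+1}}\label{sec:4k+1}

Let $M$ be oriented of dimension $d=4k+1$, and keep the notation of Proposition \ref{prop:trace}. We compare semicharacteristics over different fields, in the manner of Lusztig, Milnor and Peterson \cite{LMP}.

Let $n$ be the order of $g$, and let $\bar L$ be the quotient of $L$ by the cyclic group that $g$ generates. Let $R=\Z[\zeta_n]$, with fraction field $K$. A character $\chi$ of this cyclic group, with values in $R$, defines a local system $A_\chi$ on $\bar L$ for every $R$-module $A$. Its cochains are the $\chi$-equivariant cochains of $L$. Pullback along $\beta$ gives isomorphisms
\[
\beta^*\colon H^*(\bar L;A_\chi)\to H^*(\bar L;A_{\chi^{-1}}),\qquad\beta^*\beta^*=1 .
\]
When $A$ is a field, set
\[
b(\chi,A)=\sum_{i\le2k}\dim_AH^i(\bar L;A_\chi)\bmod2 .
\]

\begin{lem}\label{lem:fields}
For every maximal ideal $\mathfrak p\subset R$, one has $b(\chi,R/\mathfrak p)=b(\chi,K)$.
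\end{lem}

\begin{proof}
Let $\cO=R_{\mathfrak p}$, with uniformizer $\varpi$, and let $J$ be the torsion submodule of $H^{2k+1}(\bar L;\cO_\chi)$. By the universal coefficient theorem, the two sides differ by the number of cyclic summands of $J$. We must show that this number is even.

The linking pairing of $\bar L$ gives a non-singular form
\[
\lambda\colon J\times J\to K/\cO,\qquad\lambda(x,y)=\lk(x,\beta^*y).
\]
It is skew-symmetric, because $d\equiv1\bmod4$ and $\beta$ preserves the orientation. In particular, $2\lambda(x,x)=0$. Let $J_i$ be the kernel of $\varpi^i$ on $J$. The number of summands $\cO/\varpi^i$ in $J$ is the dimension of $J_i/(J_{i-1}+\varpi J_{i+1})$. On this vector space $\varpi^{i-1}\lambda$ induces a non-singular form, with values in $\varpi^{-1}\cO/\cO$. It suffices to show that these forms are alternating.

This is clear if $\mathfrak p$ is odd. If $\mathfrak p$ divides $2$, we may take $\varpi=2$, since $n$ is odd. The claim is then clear for $i\ge2$. An element $x\in J_1$ is the Bockstein of a class $a\in H^{2k}(\bar L;(R/\mathfrak p)_\chi)$. Pull $a$ back along the odd degree cover $L\to\bar L$. Then $\lambda(x,x)=0$ if and only if
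\begin{equation}\label{eqn:alternating}
\langle a\cup\beta^*\Sq^1a,[L]\rangle=0,
\end{equation}
where $\Sq^1$ is extended linearly to $H^*(L;R/\mathfrak p)$. An alternating form remains alternating after extension of scalars, so we need only check \eqref{eqn:alternating} for $a\in H^{2k}(L;\F)$. By \eqref{eqn:Sq1}, the left side is then $\langle\Sq^1N(a),[L/\beta]\rangle$. This vanishes because $L/\beta$ is orientable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:4k+1}]
Suppose that $\bar\mu_M\neq0$. Choose a finite quotient $\rho\colon\pi\to G$ in which the finitely many classes in the support of $\bar\mu_M$ remain non-trivial and distinct. Then some $\cl g$ has non-zero coefficient in $\rho_*\bar\mu_M$. By Theorem \ref{thm:complete}(i) and Corollary \ref{cor:periodic}, $g$ is real and has odd order.

If $\chi/\chi'$ has order a power of a prime $p$, then $\chi$ and $\chi'$ agree modulo any maximal ideal above $p$. By Lemma \ref{lem:fields}, $b(\chi,K)=b(\chi',K)$. Every character is a product of characters of prime power order, so $b(\chi,K)$ has a value $b$ which does not depend on $\chi$.

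Now let $\mathfrak p$ lie above $2$. The groups $H^i(\bar L;(R/\mathfrak p)_\chi)$ are the eigenspaces of $g$ on $H^i(L;R/\mathfrak p)$. Using Lemma \ref{lem:fields} once more, we find in $R/\mathfrak p$ that
\[
\sum_{i\le2k}\trace\bigl(g^*\mid H^i(L)\bigr)=b\sum_\chi\chi(g)=0 .
\]
This contradicts Proposition \ref{prop:trace}. Hence $\bar\mu_M=0$, and Theorem \ref{thm:complete}(ii) applies.
\end{proof}

\section{Proof of Theorem \ref{bigthm:space-forms}}\label{sec:space-forms}

Let $\tilde M\simeq S^d$, with $d\ge3$ odd. Then $\pi$ is finite, and it preserves the orientation by the Lefschetz theorem. We use some standard facts about periodic cohomology \cite[ch.~XII]{CE}, \cite{Swan}. The first $k$-invariant of $M$ restricts to a generator of $H^{d+1}(\pi';\Z)\cong\Z/|\pi'|$ for every subgroup $\pi'$. Every $2$-subgroup of $\pi$ is cyclic or generalized quaternion, and so contains at most one involution. The mod $2$ Betti numbers of a generalized quaternion group are $1,2,2,1$, repeated with period four.

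\begin{proof}[Proof of Theorem \ref{bigthm:space-forms}]
Let $g\ne1$ be real of odd order. Some power of $g$ generates a group $\Z/p$ which is inverted by an element of $\pi$. Inversion acts on $H^{d+1}(\Z/p;\Z)$ by $(-1)^{(d+1)/2}$, and it fixes the restriction of the $k$-invariant. Therefore $(d+1)/2$ is even.

For $i<d$ we have $H^i(\tilde M/P)\cong H^i(BP)$. The element $g$ acts trivially on this group, because it centralizes $P$. So $\kappa_M(g)$ is the parity of the sum of the first $(d+1)/2$ Betti numbers of $P$. Explicitly,
\[
\kappa_M(g)=\begin{cases}
1, & P\text{ trivial},\\
0, & P\text{ cyclic and non-trivial},\\
(d+1)/4\bmod2, & P\text{ generalized quaternion}.
\end{cases}
\]

Suppose that $\kappa_M(g)=1$. Let $P'$ be the group generated by $P$ and the element $r$ of \S\ref{sec:trace}. It acts on $\Z/p$ with kernel $P$. If $P$ is trivial, then $\Z/p\rtimes P'$ is dihedral of order $2p$. If $P$ is generalized quaternion, then $d\equiv3\bmod8$, and $\Z/p\rtimes P'$ is a group $Q(2^n,p,1)$ with $n\ge4$.

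Conversely, suppose that $\pi$ contains a subgroup $\Z/p\rtimes P''$ as in (i) or (ii), and let $g$ generate $\Z/p$. Enlarge $P''$ to a Sylow $2$-subgroup $P'$ of the group of elements conjugating $g$ to $g^{\pm1}$. We may take for $P$ the centralizer of $g$ in $P'$. In case (i), the unique involution of $P'$ lies outside $P$, so $P$ is trivial. In case (ii), $P$ is not cyclic, so it is generalized quaternion. In both cases $\kappa_M(g)=1$. The result now follows from Theorem \ref{bigthm:finite}.
\end{proof}

\end{document}
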